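\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=blue}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}

\title[Lattice spectra and boundary control in boxes]{On the observability of lattice spectra and the boundary control of the Schr\"odinger equation in boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Can a Schr\"odinger wave in a rectangular box be recovered, in a short time, from a small piece of one face? Tenenbaum and Tucsnak answered this question in dimension two. We answer it in every dimension and for all side lengths. The method also identifies the subsets of $\Z^N$ which satisfy Ingham's inequality on every open set: they are those with zero uniform density in each lattice direction. The proofs combine frequency localization, polynomial interpolation modulo a prime, and the large sieve.
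\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Schr\"odinger equation in a box}

Let $d\ge2$ and $\Omega=(0,\ell_1)\times\dots\times(0,\ell_d)$. We study the solutions of
\begin{equation}\label{eq::schrodinger}
 i\partial_tu+\Delta u=0\ \text{ in }\R\times\Omega,\qquad u|_{t=0}=u_0,
\end{equation}
under Neumann or Dirichlet boundary conditions. Given $T>0$ and a small open piece $\Gamma$ of the boundary, the question is whether $u_0$ is stably determined by the remaining boundary datum ($u$ or $\partial_\nu u$, respectively) on $(0,T)\times\Gamma$.

After rescaling the variables, this datum on the face $\{x_d=0\}$ is an exponential sum with frequencies in
\begin{equation}\label{eq::Lambda-E}
 \Lambda_E=\bigl\{(k,E(k)+m^2):k\in\Z^{d-1},\ m\in\N\bigr\},\qquad
 E(k)=\sum_{j=1}^{d-1}\frac{\ell_d^2}{\ell_j^2}k_j^2 .
\end{equation}
The normal frequency $m$ is seen only through the energy. Two modes which are close in $\Lambda_E$ may therefore have very different values of $m$, when they are nearly tangent to the face. This is the source of the difficulty.

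\subsection{Observability of a set of frequencies}

A set $\Lambda\subset\R^N$ is called \emph{observable} from an open set $\omega\subset\R^N$ if there is $C>0$ such that
\begin{equation}\label{eq::obs}
 \sum_{\xi\in\Lambda}|c_\xi|^2\le C\int_\omega\Bigl|\sum_{\xi\in\Lambda}c_\xi e^{i\xi\cdot x}\Bigr|^2\dd x
\end{equation}
for all finitely supported $(c_\xi)$. This is Ingham's inequality \cite{Ingham}; in Kahane's terminology \cite{Kahane}, $\omega$ is a domain associated with $\Lambda$. Our aim is to prove \eqref{eq::obs} for \emph{every} nonempty open set $\omega$.

\subsection{Known results}

For boundary observation in a box, the situation is the following.
\begin{itemize}
 \item In all dimensions, Lebeau \cite{Lebeau} proved observability in any time for Dirichlet conditions in smooth domains, under the geometric control condition. In a box, this condition fails for small $\Gamma$.
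 \item When $d=2$:
 \begin{itemize}
  \item Ramdani, Takahashi, Tenenbaum and Tucsnak \cite{RTTT} obtained observability in large time from arbitrarily small pieces of the boundary of a square.
  \item Tenenbaum and Tucsnak \cite{TT} treated all rectangles and all times. Any nonempty open $\Gamma$ works for Neumann conditions. For Dirichlet conditions, $\Gamma$ must meet a horizontal and a vertical side.
 \end{itemize}
\end{itemize}
The proof in \cite{TT} counts lattice points near an ellipse and is two-dimensional. To our knowledge, its extension to $d\ge3$, with $\Gamma$ small in all tangential directions, has remained open, even for a cube and in large time.

\textit{Interior observation} is much better understood. Every nonempty open set observes toral eigenfunctions (Connes \cite{Connes}) and toral Schr\"odinger waves (Jaffard \cite{Jaffard}, Komornik \cite{Komornik}, Anantharaman--Maci\`a \cite{AM}). For rough and quantitative versions see \cite{BGSZ,BZ,GMZ,LY}. The Fourier-analytic proofs split the lattice points of a sphere or a paraboloid into distant clusters of lower dimension. No such structure is known for $\Lambda_E$; see \S\ref{sec::open}.

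\textit{For general sets of frequencies,} Kahane's theory \cite{Kahane} gives \eqref{eq::obs} on every open set when $\Lambda$ is separated and balls of radius $L$ contain $o(L)$ of its points, uniformly. This condition is also necessary when $N=1$, but not when $N\ge2$, and $\Lambda_E$ does not satisfy it. Sufficient conditions of other kinds include the absence of parallelepipeds of large dimension (Hare \cite{Hare}) and porosity on lines (Cohen \cite{Cohen}).

\subsection{Notations}

Throughout, $\N=\{0,1,\dots\}$, $\#A$ is the number of elements of $A$, and $|\xi|=\max_j|\xi_j|$ on $\R^N$. On $\mathbb C^n$ we use the Hermitian norm $\|\cdot\|$ and the associated operator norm. The relation $A\lesssim_a B$ means $A\le C_aB$, and $A\sim_aB$ means that this holds in both directions.

We call $\Lambda\subset\R^N$ \emph{separated} if distinct points of $\Lambda$ are at distance at least $1$. A cube of side $2L\ge2$ then contains at most $(3L)^N$ points of $\Lambda$. For bounded $\omega$, one also has Bessel's inequality and its dual:
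\begin{equation}\label{eq::bessel}
 \int_\omega\Bigl|\sum_{\xi\in\Lambda}c_\xi e^{i\xi\cdot x}\Bigr|^2\dd x\lesssim_\omega\sum_{\xi\in\Lambda}|c_\xi|^2,
 \qquad
 \sum_{\xi\in\Lambda}\Bigl|\int_\omega F(x)e^{-i\xi\cdot x}\dd x\Bigr|^2\lesssim_\omega\|F\|_{L^2(\omega)}^2 .
\end{equation}
The first follows from Schur's test after majorizing $\mathbf 1_\omega$ by a Schwartz function.

\section{Results and perspectives}

\subsection{Main results and organization of the article}

Our first theorem, proved in \S\ref{sec::boxes}, extends the observability results of \cite{TT} to every dimension.

\begin{thm}[Observation from one face]\label{thm::box}
 Let $d\ge2$ and $T>0$. Let $\Gamma$ be a nonempty open subset of a face of $\Omega$ orthogonal to the $j$-th axis, and let $u$ solve \eqref{eq::schrodinger}.
 \begin{itemize}
  \item Under Neumann boundary conditions, for all $u_0\in L^2(\Omega)$,
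  \[
   \int_0^T\!\!\int_\Gamma|u|^2\dd\sigma\dd t\sim_{\Omega,\Gamma,T}\|u_0\|_{L^2(\Omega)}^2 .
  \]
  \item Under Dirichlet boundary conditions, for all $u_0\in H^1_0(\Omega)$,
  \[
   \int_0^T\!\!\int_\Gamma|\partial_\nu u|^2\dd\sigma\dd t\sim_{\Omega,\Gamma,T}\|\partial_{x_j}u_0\|_{L^2(\Omega)}^2 .
  \]
 \end{itemize}
\end{thm}

No arithmetic assumption is made on $\ell_1,\dots,\ell_d$. The traces are defined for finite sums of eigenfunctions and extended by continuity.

The second theorem, proved in \S\ref{sec::lattice}, settles the general question for subsets of the lattice. For $\Lambda\subset\Z^N$ and $v\in\Z^N\setminus\{0\}$, set
\[
 \rho_\Lambda(v,L)=\sup_{h\in\Z^N}\frac1L\,\#\{s\in\Z\cap[0,L]:h+sv\in\Lambda\}.
\]

\begin{thm}[Gap theorem]\label{thm::gap}
 A set $\Lambda\subset\Z^N$ is observable from every nonempty open set if and only if
 \begin{equation}\label{eq::sparse}
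  \lim_{L\to\infty}\rho_\Lambda(v,L)=0\qquad\text{for every }v\in\Z^N\setminus\{0\}.
 \end{equation}
 The constant in \eqref{eq::obs} depends only on $N$, on $\omega$, and on majorants of the functions $\rho_\Lambda(v,\cdot)$ which tend to zero.
\end{thm}

Thus the only obstructions are one-dimensional. No uniformity in $v$ is required in \eqref{eq::sparse}, and $\Lambda$ may have far more than $L$ points in balls of radius $L$.

Our starting point is the work of Germain, Moyano and Zhu \cite{GMZ}. They localize an eigenfunction in frequency using a cutoff with rapidly decaying Fourier transform. They also relate the smallness of an exponential sum on a ball to its order of vanishing at a point, which they bound from below by counting dimensions and from above by building interpolation polynomials on the spectrum. We combine these ideas as follows.
\begin{itemize}
 \item In \S\ref{sec::criterion} we show that observability follows if, at each large scale $L$, most points of each finite subset of $\Lambda$ can be interpolated by polynomials of degree $o(L)$ and size $e^{o(L)}$, with determinant at least $1$ in modulus.
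 \item In \S\ref{sec::lattice} we obtain such polynomials by reducing the frequencies modulo a prime $q\approx\eta L$, with $\eta$ small. Congruent frequencies lie on lines with short direction vectors, which is how \eqref{eq::sparse} enters.
 \item In \S\ref{sec::boxes} we do the same for $\Lambda_E$, after a quadratic change of variables which makes the frequencies integral.
\end{itemize}
The interplay between the integrality and the size of an interpolation determinant is borrowed from the method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. Binomial polynomials are used as in transcendence theory. The idea of sieving the square values of a quadratic polynomial in this control problem is due to \cite{RTTT,TT}. The results on primes that we quote are stated in Appendix~\ref{sec::primes}.

\subsection{Application to control theory}

\begin{cor}\label{cor::control}
 Let $d\ge2$, let $T>0$, and let $\Gamma$ be a nonempty open subset of $\partial\Omega$.
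 \begin{itemize}
  \item The Schr\"odinger equation is exactly controllable in $L^2(\Omega)$, in time $T$, by Neumann data in $L^2((0,T)\times\Gamma)$.
  \item It is exactly controllable in $H^{-1}(\Omega)$, in time $T$, by Dirichlet data in $L^2((0,T)\times\Gamma)$ if and only if, for each $j$, the set $\Gamma$ meets one of the two faces orthogonal to the $j$-th axis.
 \end{itemize}
\end{cor}

\begin{proof}
 The upper bounds in Theorem~\ref{thm::box}, applied to the $2d$ faces, show that the control problems are well posed. By the duality between observation and control (see \cite{TW}), the two controllability properties are respectively equivalent to
 \[
  \|u_0\|_{L^2}\lesssim\|u\|_{L^2((0,T)\times\Gamma)},\qquad
  \|\nabla u_0\|_{L^2}\lesssim\|\partial_\nu u\|_{L^2((0,T)\times\Gamma)}
 \]
 for the Neumann and the Dirichlet evolution. An open subset of $\partial\Omega$ which meets a face contains an open subset of that face, so the positive statements follow from Theorem~\ref{thm::box}. If $\Gamma$ misses both faces orthogonal to the $j$-th axis, take
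 \[
  u_0=\sin\frac{m\pi x_j}{\ell_j}\prod_{i\ne j}\sin\frac{\pi x_i}{\ell_i}.
 \]
 Then $\partial_\nu u$ is bounded on $\R\times\Gamma$ uniformly in $m$, while $\|\nabla u_0\|_{L^2}\to\infty$.
\end{proof}

\subsection{Application to algebraic spectra and gap series}

A line which is not contained in an algebraic set meets it in a bounded number of points. Theorem~\ref{thm::gap} therefore extends Connes' theorem from spheres to all algebraic sets.

\begin{cor}
 Let $V\subset\R^N$ be the common zero set of polynomials of degree at most $n$. Then $V\cap\Z^N$ is observable from every nonempty open set if and only if $V$ contains no line through two lattice points. The constant depends only on $N$, $n$ and $\omega$.
\end{cor}

Apply this to the graph of a polynomial $P$ with integer coefficients. The group $e^{itP(D)}$ on $\T^d$ is observable from every nonempty open set, in every positive time, exactly when $s\mapsto P(k+sv)$ is not affine for any $k\in\Z^d$ and $v\in\Z^d\setminus\{0\}$. No convexity is needed: $P(k)=k_1^2+k_2^2-3k_3^2$ is an example.

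By Szemer\'edi's theorem \cite{Sz}, condition \eqref{eq::sparse} also holds for every subset of $\Z^N$ which does not contain arbitrarily long arithmetic progressions.

Finally, suppose that $\Lambda$ satisfies \eqref{eq::sparse} and that $f$ is a distribution on $\T^N$ with spectrum in $\Lambda$. Applying \eqref{eq::obs} to mollifications of $f$ shows that if $f$ is square integrable on some nonempty open set, then $f\in L^2(\T^N)$. If $f$ vanishes on such a set, then $f=0$.

\subsection{Open questions}\label{sec::open}

Join two points of $\Lambda_E$ when their distance is at most $R$. We do not know whether the connected components of this graph have size bounded in terms of $R$ and $E$. For the cube, this asks how long a walk with bounded steps can stay among the points where a quadratic polynomial takes square values. The question resembles B\"uchi's problem \cite{PPV}, and our proof avoids it.

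We have not tried to estimate the constants. It would be interesting to find the cost of the controls in Corollary~\ref{cor::control} as $T\to0$, and to know whether $\Gamma$ may be any boundary set of positive measure in the Neumann case.

\section{From interpolation to observability}\label{sec::criterion}

\subsection{A criterion}

For $L,D>0$, let $\mathcal P(L,D)$ be the set of real polynomials $p$ on $\R^N$ such that
\[
 |p(\xi)|\le\bigl(2+|\xi|/L\bigr)^D\qquad\text{for all }\xi\in\R^N.
\]
These polynomials have degree at most $D$, and their coefficients are bounded in terms of $N$, $L$ and $D$.

\begin{df}\label{def::interp}
 A separated set $\Lambda\subset\R^N$ has the \emph{interpolation property} if for every $\epsilon>0$ there is $L_\epsilon$ for which the following holds. For all $L\ge L_\epsilon$, all $\xi_0\in\Lambda$ and all nonempty $S\subset(\Lambda-\xi_0)\cap[-L,L]^N$, there are an integer $n\ge\frac9{10}\#S$, points $\xi_1,\dots,\xi_n\in S$, and polynomials $p_1,\dots,p_n\in\mathcal P(L,\epsilon L)$ with
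 \[
  \bigl|\det\bigl(p_j(\xi_i)\bigr)_{1\le i,j\le n}\bigr|\ge1 .
 \]
\end{df}

\begin{prop}\label{prop::criterion}
 A separated set with the interpolation property is observable from every nonempty open set $\omega$. The constant depends only on $N$, $\omega$ and the function $\epsilon\mapsto L_\epsilon$.
\end{prop}

The idea is simplest for a sum $\sum_{\xi\in S}w_\xi e^{i\xi\cdot x}$, with all $w_\xi\ne0$, which vanishes to order greater than $2D$ at the origin. The polynomials of degree at most $D$ then restrict to a totally isotropic subspace for the nondegenerate form $\sum_Sw_\xi p(\xi)p'(\xi)$. They can thus interpolate at no more than half of the points of $S$. The next lemma is a stable version of this remark.

\subsection{The estimate at a dominant frequency}

\begin{lem}\label{lem::local}
 Let $\Lambda$ have the interpolation property and let $0<r\le1$. There are $\kappa>0$ and a finite set $\mathcal G$ of bounded functions supported in $[-r,r]^N$, depending only on $N$, $r$ and $\epsilon\mapsto L_\epsilon$, with the following property. If $\xi_0\in\Lambda$ and $(c_\xi)$ is a finitely supported sequence on $\Lambda-\xi_0$ such that
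 \[
  c_0=1,\qquad|c_\xi|\le(1+|\xi|)^N,
 \]
 then
 \[
  \max_{g\in\mathcal G}\Bigl|\int g(x)\sum_\xi c_\xi e^{i\xi\cdot x}\dd x\Bigr|\ge\kappa .
 \]
\end{lem}

\begin{proof}
 \emph{Step 1: parameters and cutoffs.}
 Let $B=10N$, fix a positive integer $J$ with $(11/10)^J\ge B^{N+1}$, and put
 \[
  \theta=\frac1{4J},\qquad\epsilon=\frac{\theta r}{16e\ln3}.
 \]
 To a positive integer $\nu$ we associate $L=e\nu/r$ and $D=\epsilon L$, so that
 \begin{equation}\label{eq::D}
  3^{8D}=e^{\theta\nu/2},\qquad D\le\nu/64 .
 \end{equation}
 We only use $\nu\ge\nu_0$, where $\nu_0$ is a large integer depending on $N$, $r$ and $L_\epsilon$. In particular $L\ge L_\epsilon$ and $\nu-2D\ge2N+1$. Define
 \[
  \psi_\nu(\xi)=\prod_{j=1}^N\Bigl(\frac{\sin(r\xi_j/\nu)}{r\xi_j/\nu}\Bigr)^\nu .
 \]
 Since $\frac{\sin t}t\ge e^{-t^2/5}$ for $|t|\le1$, we have
 \begin{equation}\label{eq::psi}
  |\psi_\nu(\xi)|\le\min\Bigl\{1,\,e^{-\nu}\Bigl(\frac L{|\xi|}\Bigr)^\nu\Bigr\},\qquad
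  \psi_\nu(\xi)\ge e^{-\nu/5}\ \text{ if }|\xi|\le\frac\nu{Nr}.
 \end{equation}
 The function $\psi_\nu$ is the Fourier transform of a probability measure on $[-r,r]^N$. If the monomial $\xi^\alpha$ has degree at most $2D$, then $\xi^\alpha\psi_\nu$ is integrable. Hence
 \begin{equation}\label{eq::g}
  \xi^\alpha\psi_\nu(\xi)=\int g_{\nu,\alpha}(x)e^{i\xi\cdot x}\dd x
 \end{equation}
 for a bounded function $g_{\nu,\alpha}$ supported in $[-r,r]^N$.

 \smallskip
 \emph{Step 2: choice of a scale.}
 Let
 \[
  \mathcal N(\nu)=\#\Bigl\{\xi:|\xi|\le\frac\nu{Nr},\ |c_\xi|\ge e^{-\nu/20}\Bigr\},
 \]
 so that $1\le\mathcal N(\nu)\le(3\nu/r)^N$. Fix $k_0$ with $B^{k_0}>(3\nu_0/r)^N$. There is $\nu\in\{B^k\nu_0:0\le k<k_0\}$ such that
 \begin{equation}\label{eq::doubling}
  \mathcal N(B\nu)\le B^{N+1}\mathcal N(\nu).
 \end{equation}
 Otherwise we would have $B^{(N+1)k_0}\le\mathcal N(B^{k_0}\nu_0)\le(3\nu_0/r)^NB^{Nk_0}$. We fix such a $\nu$.

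 \smallskip
 \emph{Step 3: choice of a level.}
 Set $w_\xi=c_\xi\psi_\nu(\xi)$ and $S(t)=\{\xi:|w_\xi|\ge e^{-t\nu}\}$. By \eqref{eq::psi}, $\#S(\frac14)\ge\mathcal N(\nu)$, and
 \begin{equation}\label{eq::tail}
  |w_\xi|\le(2L)^Ne^{-\nu}\Bigl(\frac L{|\xi|}\Bigr)^{\nu-N}\qquad\text{for }|\xi|>L.
 \end{equation}
 For large $\nu_0$ this gives $S(\frac12)\subset[-L,L]^N$. Moreover $|c_\xi|\ge e^{-\nu/2}$ on $S(\frac12)$, so $\#S(\frac12)\le\mathcal N(B\nu)$. By \eqref{eq::doubling}, $\#S(\frac12)\le B^{N+1}\#S(\frac14)$. Dividing $[\frac14,\frac12]$ into $J$ intervals of length $\theta$, we find $t\in[\frac14,\frac12-\theta]$ with
 \[
  \#S(t+\theta)\le\tfrac{11}{10}\,\#S(t).
 \]
 Put $\mu=e^{-t\nu}$. Apply Definition~\ref{def::interp} to $S=S(t)$, which contains $0$. We obtain points $\xi_1,\dots,\xi_n$ and polynomials $p_1,\dots,p_n\in\mathcal P(L,D)$. The points are distinct, because the determinant is nonzero.

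 \smallskip
 \emph{Step 4: the matrix of moments.}
 Consider the $n\times n$ matrix
 \[
  M=\Bigl(\sum_\xi w_\xi\,p_j(\xi)p_l(\xi)\Bigr)_{j,l}=M_0+M_1+M_2 .
 \]
 Here $M_0$ is the contribution of $\xi_1,\dots,\xi_n$, $M_1$ that of the other points of $S(t+\theta)$, and $M_2$ that of all remaining points. Each point contributes a matrix of rank at most one, so
 \[
  \operatorname{rank}M_1\le\tfrac{11}{10}\#S(t)-n\le\tfrac29n\le\tfrac n4 .
 \]

 We have $M_0=V^{\mathsf T}WV$, with $V=(p_j(\xi_i))_{i,j}$ and $W=\operatorname{diag}(w_{\xi_i})$. The singular values of $V$ are at most $K=(3L)^N3^D$, and their product is at least $1$. At most $n/4$ of them can therefore be smaller than $K^{-3}$. Consequently there are subspaces $X,X'\subset\mathbb C^n$, each of codimension at most $n/4$, such that
 \[
  \|Vy\|\ge K^{-3}\|y\|\ \text{ on }X,\qquad\|V^{\mathsf T}y\|\ge K^{-3}\|y\|\ \text{ on }X'.
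 \]
 The space $X\cap(WV)^{-1}X'\cap\ker M_1$ has codimension at most $3n/4$, so it contains a unit vector $y$. As $|w_{\xi_i}|\ge\mu$ for all $i$,
 \[
  \|(M_0+M_1)y\|=\|V^{\mathsf T}WVy\|\ge\mu K^{-6}.
 \]

 By \eqref{eq::tail}, every entry of $M_2$ has modulus at most
 \[
  9^D\Bigl[(3L)^N\mu e^{-\theta\nu}+(2L)^Ne^{-\nu}\sum_{|\xi|>L}\Bigl(\frac L{|\xi|}\Bigr)^{\nu-N-2D}\Bigr]
  \lesssim_N9^DL^{2N}\mu e^{-\theta\nu}.
 \]
 We used separation, $\nu-N-2D\ge N+1$, and $e^{-\nu}\le\mu e^{-\theta\nu}$. Since $n\le(3L)^N$, it follows from \eqref{eq::D} that
 \[
  \mu^{-1}K^6\|M_2\|\lesssim_NL^{9N}3^{8D}e^{-\theta\nu}=L^{9N}e^{-\theta\nu/2}.
 \]
 For large $\nu_0$ we get $\|M_2\|\le\frac12\mu K^{-6}$, and thus $\|M\|\ge\frac12\mu K^{-6}$.

 Some entry of $M$ therefore has modulus at least $\frac12e^{-\nu/2}K^{-6}(3L)^{-N}$. Expand the corresponding polynomial $p_jp_l\in\mathcal P(L,2D)$ into monomials. One of the numbers $\sum_\xi c_\xi\,\xi^\alpha\psi_\nu(\xi)$, with $\xi^\alpha$ of degree at most $2D$, is then bounded from below in modulus by a positive constant depending only on $N$, $r$ and $\nu$. There are only $k_0$ possible values of $\nu$. In view of \eqref{eq::g}, we may take for $\mathcal G$ the set of the corresponding functions $g_{\nu,\alpha}$.
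\end{proof}

\subsection{Summation over the frequencies}

\begin{proof}[Proof of Proposition~\ref{prop::criterion}]
 Translating $\omega$ only changes the phases of the coefficients, so we may assume that $[-r,r]^N\subset\omega$ for some $r\in(0,1]$. Let $f=\sum c_\xi e^{i\xi\cdot x}$ be a nonzero finite sum. Call $\xi_0\in\Lambda$ \emph{dominant} if
 \[
  |c_\xi|\le|c_{\xi_0}|(1+|\xi-\xi_0|)^N\qquad\text{for all }\xi\in\Lambda .
 \]
 For $\zeta\in\Lambda$, let $\zeta^*$ maximize $\xi\mapsto|c_\xi|(1+|\xi-\zeta|)^{-N}$. The inequality
 \[
  1+|\xi-\zeta|\le(1+|\xi-\zeta^*|)(1+|\zeta^*-\zeta|)
 \]
 shows that $\zeta^*$ is dominant. Also $|c_\zeta|\le|c_{\zeta^*}|(1+|\zeta^*-\zeta|)^{-N}$. Since $\Lambda$ is separated, summing the squares gives
 \[
  \sum_{\zeta\in\Lambda}|c_\zeta|^2\lesssim_N\sum_{\xi_0\text{ dominant}}|c_{\xi_0}|^2 .
 \]
 For each dominant $\xi_0$, apply Lemma~\ref{lem::local} to the sequence $c_{\xi_0+\xi}/c_{\xi_0}$. Together with \eqref{eq::bessel}, this yields
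 \[
  \kappa^2\sum_{\xi_0\text{ dominant}}|c_{\xi_0}|^2
  \le\sum_{g\in\mathcal G}\sum_{\xi_0\in\Lambda}\Bigl|\int g(x)f(x)e^{-i\xi_0\cdot x}\dd x\Bigr|^2
  \lesssim\int_\omega|f|^2\dd x.\qedhere
 \]
\end{proof}

\section{Subsets of the lattice}\label{sec::lattice}

This section proves Theorem~\ref{thm::gap}. We write $\Pi(Q)$ for the set of primes in $(Q,2Q]$, and recall that $\#\Pi(Q)\sim Q/\ln Q$ for $Q\ge3$.

\subsection{Sums with a high order of vanishing}

We first show that \eqref{eq::sparse} is necessary, by the dimension count of \cite{GMZ}. If it fails, there are $v\ne0$, $\rho>0$ and arbitrarily large $L$ for which $\Lambda$ contains points $h+s_iv$, with $0\le s_1<\dots<s_n\le L$ and $n\ge\rho L$. Choose $(a_i)$ with $\sum|a_i|^2=1$ and $\sum_ia_is_i^j=0$ for $0\le j\le n-2$. For $|t|\le\rho/10$ and large $L$, Taylor's formula gives
\[
 \Bigl|\sum_ia_ie^{is_it}\Bigr|\le\sqrt n\,\frac{(L|t|)^{n-1}}{(n-1)!}
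 \le\sqrt n\Bigl(\frac{eL|t|}{n-1}\Bigr)^{n-1}\le\sqrt n\,2^{1-n}.
\]
Taking $t=v\cdot x$, we see that $\Lambda$ is not observable from $\{x:|x|<1,\ |v\cdot x|<\rho/10\}$.

\subsection{Interpolation modulo a prime}

For $\alpha\in\N^N$ and $z\in\R^N$, let $\binom z\alpha=\prod_j\binom{z_j}{\alpha_j}$. This polynomial takes integer values on $\Z^N$.

\begin{lem}\label{lem::modq}
 Let $q$ be a prime, and let $z^1,\dots,z^n\in\Z^N$ be pairwise incongruent modulo $q$. There are $\alpha^1,\dots,\alpha^n\in\{0,\dots,q-1\}^N$ such that $\det\bigl(\binom{z^i}{\alpha^j}\bigr)$ is a nonzero integer. Moreover,
 \begin{equation}\label{eq::binom}
  \Bigl|\binom z\alpha\Bigr|\le\Bigl(e\Bigl(1+\frac{|z|}q\Bigr)\Bigr)^{Nq}
  \qquad\text{for }z\in\R^N,\ \alpha\in\{0,\dots,q-1\}^N .
 \end{equation}
\end{lem}

\begin{proof}
 For $a<q$, the polynomial $\binom Xa$ reduces modulo $q$ to a polynomial of degree exactly $a$. The polynomials $\binom z\alpha$ with $\alpha\in\{0,\dots,q-1\}^N$ thus span all functions on $\mathbb F_q^N$. Hence the integer matrix $\bigl(\binom{z^i}\alpha\bigr)_{i,\alpha}$ has rank $n$ modulo $q$, and one of its $n\times n$ minors is nonzero. For \eqref{eq::binom}, note that if $x\in\R$ and $a<q$, then
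 \[
  \Bigl|\binom xa\Bigr|\le\frac{(|x|+q)^a}{a!}=\Bigl(1+\frac{|x|}q\Bigr)^a\frac{q^a}{a!}\le\Bigl(1+\frac{|x|}q\Bigr)^qe^q .\qedhere
 \]
\end{proof}

\subsection{Sets which are sparse along lines}

The following lemma says that a sparse set of integers is almost disjoint from most of its prime translates.

\begin{lem}\label{lem::shifts}
 Let $Q\ge3$, and let $A\subset\Z$ be a finite set with at most $\rho Q$ points in each interval of length $Q$. Then
 \[
  \frac1{\#\Pi(Q)}\sum_{q\in\Pi(Q)}\#\{a\in A:a+q\in A\}\lesssim\Bigl(\rho^{1/2}+\frac{\ln Q}Q\Bigr)^{1/2}\#A .
 \]
\end{lem}

\begin{proof}
 Put $P=\#\Pi(Q)$ and $F(a)=P^{-1}\sum_{q\in\Pi(Q)}\mathbf 1_A(a+q)$. The left side is $\sum_{a\in A}F(a)$, which is at most $(\#A)^{1/2}\|F\|_{\ell^2}$. Let $R(n)$ be the number of pairs of elements of $\Pi(Q)$ with difference $n$. Then
 \[
  \|F\|_{\ell^2}^2=P^{-2}\sum_{a,a'\in A}R(a-a'),
 \]
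 with $R(0)=P$ and $R(n)=0$ for $|n|\ge Q$. For fixed $a$, Lemma~\ref{lem::pairs} and the Cauchy--Schwarz inequality give
 \[
  P^{-2}\sum_{a'\in A}R(a-a')\lesssim\frac1P+\frac1Q\sum_{\substack{a'\in A\\0<|a-a'|<Q}}\frac{|a-a'|}{\varphi(|a-a'|)}\lesssim\frac{\ln Q}Q+\rho^{1/2}.\qedhere
 \]
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm::gap}]
 By Proposition~\ref{prop::criterion}, it suffices to check the interpolation property. Given $\epsilon>0$, choose $\eta\in(0,1)$ with
 \[
  2N\eta\bigl(1+\log_2(e/\eta)\bigr)\le\epsilon ,
 \]
 and set $Q=\eta L$. For $q\in\Pi(Q)$,
 \[
  e\Bigl(1+\frac{|z|}q\Bigr)\le\frac e\eta\Bigl(2+\frac{|z|}L\Bigr)\le\Bigl(2+\frac{|z|}L\Bigr)^{1+\log_2(e/\eta)} .
 \]
 So the polynomials in \eqref{eq::binom} belong to $\mathcal P(L,\epsilon L)$.

 Let $S\subset(\Lambda-\xi_0)\cap[-L,L]^N$ be nonempty, and let $S_q$ be the set of points of $S$ which are congruent modulo $q$ to another point of $S$. If $h\in S_q$, then $h+qv\in S$ for some $v\in\Z^N$ with $0<|v|\le2/\eta$. For each such $v$, split $S$ into cosets of $\Z v$ and apply Lemma~\ref{lem::shifts} to each coset. We obtain
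 \[
  \frac1{\#\Pi(Q)}\sum_{q\in\Pi(Q)}\#S_q\lesssim\#S\sum_{0<|v|\le2/\eta}\Bigl(\rho_\Lambda(v,Q)^{1/2}+\frac{\ln Q}Q\Bigr)^{1/2}.
 \]
 The number of terms in the last sum is independent of $L$, so it tends to zero as $L\to\infty$, by \eqref{eq::sparse}. For large $L$ there is therefore $q\in\Pi(Q)$ with $\#S_q\le\frac1{10}\#S$. Lemma~\ref{lem::modq}, applied to $S\setminus S_q$, gives the required determinant. The threshold $L_\epsilon$ depends only on $N$, $\epsilon$ and majorants of finitely many functions $\rho_\Lambda(v,\cdot)$.
\end{proof}

\section{Boundary traces in a box}\label{sec::boxes}

For general side lengths, $\Lambda_E$ is not contained in a lattice. We will give its points integer coordinates which are polynomial functions of the frequency. Congruences between these coordinates lead to the following counting problem.

\subsection{Square values near a line}

\begin{lem}\label{lem::squares}
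 Let $B\ge1$ and let $Q$ be large in terms of $B$. Suppose that
 \[
  (\ln Q)^{-B}\le\alpha\le(\ln Q)^B,\qquad1\le R\le(\ln Q)^B,\qquad\gamma\in\R,\qquad M\in\Z .
 \]
 Then the number of $(q,n)\in\Z^2$ such that
 \[
  Q<q\le2Q,\qquad|n-\alpha q-\gamma|\le R,\qquad M-qn\text{ is a perfect square},
 \]
 is $\lesssim_BQ(\ln Q)^{-B}$.
\end{lem}

There is no restriction on the sizes of $\gamma$ and $M$. The positivity of $\alpha$ is essential.

\begin{proof}
 Let $X=Q^{1/2}$. By Dirichlet's approximation theorem, there are coprime integers $a,b$ with $1\le b\le X$ and $|b\alpha-a|\le1/X$. Since $Q$ is large, $a\ge1$ and $ab\le Q^2$. Cover $(Q,2Q]$ by at most $2Q/(bX)$ intervals of length $bX$, and fix one of them, say $I$.

 For the pairs $(q,n)$ under consideration with $q\in I$, the integer
 \[
  w=aq-bn=(a-b\alpha)q-b\gamma-b(n-\alpha q-\gamma)
 \]
 lies in a fixed interval of length $3bR$. The pairs with a given value of $w$ have the form $(q_0+bs,n_0+as)$, where the integer $s$ lies in an interval of length $X$. On them, $M-qn$ equals
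 \[
  F_w(s)=M-(q_0+bs)(n_0+as).
 \]
 This quadratic polynomial has leading coefficient $-ab$ and discriminant $\Delta_w=w^2+4abM$.

 Let $\mathcal L$ be the set of primes $p\in[7,Q^{1/4}]$ which do not divide $ab$, so that $\#\mathcal L\gtrsim Q^{1/4}/\ln Q$. Call $p\in\mathcal L$ \emph{useful} for $w$ if $p\nmid\Delta_w$ or $\bigl(\frac{-ab}p\bigr)=-1$. For a useful prime, $F_w(s)$ is a quadratic non-residue for at least $(p-3)/2\ge p/4$ classes $s$ modulo $p$. Indeed, if $p\nmid\Delta_w$, then $F_w$ has at most two roots modulo $p$ and
 \[
  \sum_{s\bmod p}\Bigl(\frac{F_w(s)}p\Bigr)=-\Bigl(\frac{-ab}p\Bigr).
 \]
 If $p\mid\Delta_w$, then $F_w(s)\equiv-ab(s-s_0)^2$ for some $s_0$, and there are $p-1$ such classes.

 Call $w$ \emph{regular} if at least $Q^{1/5}$ primes are useful for it. By Lemma~\ref{lem::sieve}, a regular $w$ contributes $\lesssim XQ^{-1/5}$ pairs. We make two observations on the other values.
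 \begin{itemize}
  \item At most two of the values of $w$ attached to $I$ are not regular. Suppose that there were three, $w_1,w_2,w_3$. For all but $3Q^{1/5}$ primes $p\in\mathcal L$ we would have $w_1^2\equiv w_2^2\equiv w_3^2\pmod p$, and hence
  \[
   p\mid(w_1-w_2)(w_1-w_3)(w_2-w_3).
  \]
  This product is nonzero and has modulus at most $Q^3$, so it has $O(\ln Q)$ prime factors. That contradicts the size of $\mathcal L$.
  \item If $b\le(\ln Q)^B$, then every $w$ is regular. In this case $4ab\le8(\ln Q)^{3B}$. By Lemma~\ref{lem::SW}, more than $Q^{1/5}$ primes of $\mathcal L$ are congruent to $-1$ modulo $4ab$. For these primes, quadratic reciprocity gives $\bigl(\frac{ab}p\bigr)=1$ and $\bigl(\frac{-1}p\bigr)=-1$, so they are useful.
 \end{itemize}
 Each value of $w$ contributes at most $X+1$ pairs. Summing over $w$ and $I$, the total number of pairs is
 \[
  \lesssim\frac Q{bX}\Bigl(bR\,XQ^{-1/5}+X\,\mathbf 1_{b>(\ln Q)^B}\Bigr)\le RQ^{4/5}+Q(\ln Q)^{-B}.\qedhere
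 \]
\end{proof}

\subsection{The interpolation property}

\begin{thm}\label{thm::LambdaE}
 Let $d\ge2$ and let $E$ be any positive definite real quadratic form on $\R^{d-1}$. Then the set
 \[
  \Lambda_E=\{(k,E(k)+m^2):k\in\Z^{d-1},\ m\in\N\}
 \]
 is observable from every nonempty open subset of $\R^d$.
\end{thm}

\begin{proof}
 The set $\Lambda_E$ is separated, and each of its points determines $(k,m)$. We check the interpolation property with $N=d$. Implicit constants may depend on $d$ and $E$.

 Fix $\xi_0=(k_0,E(k_0)+m_0^2)$, and write $\nabla E(k_0)=a+\beta$ with $a\in\Z^{d-1}$ and $\beta\in[0,1)^{d-1}$. For $\xi=(h,\sigma)\in\R^{d-1}\times\R$, define
 \[
  z(\xi)=\bigl(h,\ \sigma-\beta\cdot h-E(h)\bigr).
 \]
 This is a polynomial map, and $|z(\xi)|\lesssim(1+|\xi|)^2$ uniformly in $\xi_0$. At the point $\xi=(k,E(k)+m^2)-\xi_0$, it takes the value
 \begin{equation}\label{eq::z}
  z(\xi)=\bigl(k-k_0,\ a\cdot(k-k_0)+m^2-m_0^2\bigr)\in\Z^d .
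 \end{equation}
 Let $L$ be large and put $Q=L/(\ln L)^2$. For $q\in\Pi(Q)$ and $\alpha\in\{0,\dots,q-1\}^d$, the bound \eqref{eq::binom} gives
 \[
  \Bigl|\binom{z(\xi)}\alpha\Bigr|\le\Bigl(CL^2\bigl(2+|\xi|/L\bigr)^2\Bigr)^{2dQ}\le\bigl(2+|\xi|/L\bigr)^{C'L/\ln L}.
 \]
 For any given $\epsilon>0$, these polynomials in $\xi$ thus belong to $\mathcal P(L,\epsilon L)$ once $L$ is large.

 Let $S\subset(\Lambda_E-\xi_0)\cap[-L,L]^d$ be nonempty, and fix $\xi\in S$, corresponding to $(k,m)$. Call $q\in\Pi(Q)$ \emph{bad} for $\xi$ if $z(\xi')\equiv z(\xi)\pmod q$ for some other point $\xi'\in S$, corresponding to $(k',m')$. By \eqref{eq::z}, this means that
 \[
  k'=k+qv,\qquad m'^2=m^2-qn,
 \]
 for some $v\in\Z^{d-1}$ and $n\in\Z$. Necessarily $|v|\le2(\ln L)^2$. We count the bad primes according to $v$.
 \begin{itemize}
  \item If $v=0$, then $0<|m'^2-m^2|\le2L$. There are $O(\sqrt L)$ such $m'$. Since $Q^2>2L$, each difference $m'^2-m^2$ has at most one prime factor larger than $Q$. This accounts for $O(\sqrt L)$ bad primes.
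  \item If $v\ne0$, the last coordinate of $\xi'-\xi$ is
  \[
   E(k+qv)-E(k)-qn=q\bigl(E(v)q+\nabla E(k)\cdot v-n\bigr),
  \]
  and it has modulus at most $2L$. Therefore
  \[
   |n-E(v)q-\nabla E(k)\cdot v|\le2(\ln L)^2,
  \]
  while $m^2-qn$ is a square. As $1\lesssim E(v)\lesssim(\ln L)^4$, Lemma~\ref{lem::squares} applies with $B=2d+5$. Summing over the $O((\ln L)^{2d-2})$ values of $v$ gives $O(Q(\ln Q)^{-7})$ bad primes.
 \end{itemize}
 For large $L$, uniformly in $\xi_0$, $S$ and $\xi$, at most one tenth of the primes in $\Pi(Q)$ are bad for $\xi$. By averaging, some $q\in\Pi(Q)$ is bad for at most one tenth of the points of $S$. The images under $z$ of the remaining points are pairwise incongruent modulo $q$. Lemma~\ref{lem::modq} now gives the interpolation property, and Proposition~\ref{prop::criterion} concludes the proof.
\end{proof}

\begin{rem}
 The logarithmic loss in the size of the polynomials comes from the quadratic term in $z$. It is the reason for taking $Q=L/(\ln L)^2$ here, and for asking in Lemma~\ref{lem::squares} for an arbitrary power of the logarithm.
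\end{rem}

\subsection{Proof of Theorem~\ref{thm::box}}

By symmetry, we may assume that $j=d$ and $\Gamma\subset\{x_d=0\}$. Set $y_i=\pi x_i/\ell_i$ and $s=-\pi^2t/\ell_d^2$, and let $E$ be as in \eqref{eq::Lambda-E}. By density, it suffices to consider finite sums of eigenfunctions.

Under Neumann conditions,
\[
 u=\sum_{k\in\N^{d-1}}\sum_{m\in\N}a_{k,m}\,e^{is(E(k)+m^2)}\cos(my_d)\prod_{i<d}\cos(k_iy_i),
 \qquad\|u_0\|_{L^2}^2\sim\sum|a_{k,m}|^2 .
\]
Put $y_d=0$ and expand the cosines. The trace becomes an exponential sum in $(y_1,\dots,y_{d-1},s)$ with frequencies in $\Lambda_E$. Different pairs $(k,m)$ give different frequencies, so its coefficients satisfy $\sum|c_\xi|^2\sim_d\sum|a_{k,m}|^2$. The lower bound follows from Theorem~\ref{thm::LambdaE}, and the upper bound from \eqref{eq::bessel}.

Under Dirichlet conditions, the cosines are replaced by sines and all indices are positive. The normal derivative on $\{x_d=0\}$ is again an exponential sum with frequencies in $\Lambda_E$. Its coefficients satisfy
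\[
 \sum|c_\xi|^2\sim\sum m^2|a_{k,m}|^2\sim\|\partial_{x_d}u_0\|_{L^2}^2 ,
\]
and the same two inequalities apply. \qed

\appendix

\section{Classical estimates on primes}\label{sec::primes}

We record the three results used above. Here $\varphi$ is Euler's function.

\begin{lem}[Prime pairs; see {\cite[Chapters 2 and 3]{MV}}]\label{lem::pairs}
 For $Q\ge3$ and $1\le n\le Q$, the number of primes $q\le2Q$ such that $q+n$ is prime is
 \[
  \lesssim\frac n{\varphi(n)}\,\frac Q{(\ln Q)^2}.
 \]
 Moreover, $\sum_{n\le Q}(n/\varphi(n))^2\lesssim Q$.
\end{lem}

\begin{lem}[Large sieve; see {\cite[Chapter 7]{IK}}]\label{lem::sieve}
 Let $X\ge1$ and let $\mathcal L$ be a nonempty set of primes not exceeding $X^{1/2}$. If a set of integers in an interval of length $X$ avoids at least $p/4$ residue classes modulo each $p\in\mathcal L$, then it has $\lesssim X/\#\mathcal L$ elements.
\end{lem}

\begin{lem}[Siegel--Walfisz; see {\cite[Chapter 5]{IK}}]\label{lem::SW}
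 Let $A>0$. If $x$ is large in terms of $A$, $n\le(\ln x)^A$ and $\gcd(a,n)=1$, then at least $x/(2\varphi(n)\ln x)$ primes $p\le x$ satisfy $p\equiv a\pmod n$.
\end{lem}

\end{document}
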